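# Logarithmic growth of the injectivity radius in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an infinite-volume locally symmetric space of a simple Lie group of real rank at least two. Frączyk and Gelander proved that the injectivity radius of $M$ is unbounded. Gekhtman, Machado, Solan and Yifrach showed that it reaches $c\log\log\log\log R$ within distance $R$ of a base point. We improve this to $c\log R$. Moreover, the random walk on $M$ has injectivity radius at least $c\log n$ at time $n$ with probability $1-O(n^{-c})$. For quotients of finite volume $V$, the injectivity radius is at least $c\log\log V$ outside a set of relative volume $O((\log V)^{-c})$.

## 1. Introduction

Throughout, $G$ is a connected centre-free simple Lie group of real rank at least two, $K$ is a maximal compact subgroup, $\Gamma<G$ is discrete, and $M=K\backslash G/\Gamma$. For $x=Kg\Gamma$ put
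$$\operatorname{inj}(x)=\tfrac12\inf_{\gamma\in\Gamma\setminus\{1\}}d(Kg,Kg\gamma).$$
The letters $c,C$ denote small and large positive constants that depend only on $G$ and may change from line to line.

### Previous results

Frączyk and Gelander [FG] proved Margulis' conjecture that $\operatorname{inj}$ is unbounded when $\operatorname{vol}M=\infty$. They also showed that the Cesàro averages of a certain random walk leave every thin part, and they asked for a quantitative version. Earlier, Abért et al. [A+] had shown that for lattices the proportion of $M$ where $\operatorname{inj}\le r$ tends to zero as $\operatorname{vol}M\to\infty$. Neither proof gives a rate. For products of simple groups, which we do not treat, see [BGL, MY].

To our knowledge, the best rates are those of Gekhtman, Machado, Solan and Yifrach [GMSY1, GMSY2]. Write $\log^{(m)}$ for the $m$-fold iterated logarithm, and $\log^*V$ for the number of logarithms needed to bring $V$ below $e$. They prove:

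* If $\operatorname{vol}M=\infty$, then $\sup_{B(x,R)}\operatorname{inj}\ge c\log^{(4)}R$ for large $R$.
* In that case, for large $n$, the $n$-th Cesàro average of the heat kernel gives mass at least $1-\varepsilon$ to $\{\operatorname{inj}\ge c\log^{(m)}n\}$, where $m=O(\varepsilon^{-8})$.
* If $\operatorname{vol}M=V<\infty$ and $r$ is fixed, the proportion of $M$ where $\operatorname{inj}\le r$ is $O((\log^*V)^{-1/8})$.

### New results

Let $\mu$ be the probability measure of [GLM] that is used in [FG]. It is the law of $ks_0k'$, where $k,k'$ are independent Haar-random elements of $K$ and $s_0\notin K$ is a certain fixed element. The random walk from $x=Kg\Gamma$ is $x_n=Kg_n\cdots g_1g\Gamma$, with the $g_i$ independent of law $\mu$. Let $\rho(x)\in(0,1]$ be the discreteness radius, defined in §2. It satisfies $\rho(x)\ge c\min(1,\operatorname{inj}(x))$.

**Theorem 1.1.** *For every discrete $\Gamma<G$, every $x\in M$ and every integer $n$ with*
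$$C\log(2/\rho(x))\le n\le c\log\operatorname{vol}M,$$
*we have $\mathbb E\,e^{-\operatorname{inj}(x_n)}\le Cn^{-c}$. Consequently*
$$\mathbb P\big(\operatorname{inj}(x_n)\le r\big)\le Ce^{r}n^{-c}\qquad(r\ge0).$$

The upper restriction on $n$ is void in infinite volume. No Cesàro average is taken.

**Corollary 1.2.** *If $\operatorname{vol}M=\infty$, then for every $x\in M$ and every $R\ge C\log(2/\rho(x))$,*
$$\sup_{B(x,R)}\operatorname{inj}\ \ge\ c\log R .$$

**Corollary 1.3.** *If $3\le V=\operatorname{vol}M<\infty$, then for all $r\ge 0$,*
$$\operatorname{vol}\{x\in M:\operatorname{inj}(x)\le r\}\le Ce^{r}(\log V)^{-c}\,V .$$

**Corollary 1.4.** *Let $\Gamma$ be a lattice and $\gamma\in\Gamma\setminus\{1\}$. The normal closure of $\gamma$ has index at most $\exp(C_\Gamma\|\operatorname{Ad}\gamma\|^{C})$ in $\Gamma$, where $C_\Gamma$ depends only on $\Gamma$.*

Stronger bounds than Corollary 1.3 are known for congruence covers of a fixed compact arithmetic manifold [A+]; the corollary applies to all lattices. We do not know whether $\log R$ is optimal in Corollary 1.2. The trivial upper bound is linear.

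### Method

As in [GMSY1, GMSY2], we work on $G/\Gamma$ with a measure that is almost invariant under the group $AN$ of an Iwasawa decomposition. We obtain further invariance from stabilisers and conclude with property (T). Averaging along a singular direction and applying the Mautner phenomenon goes back to Margulis [Ma] and Nevo–Zimmer [NZ].

Three new steps keep every loss polynomial.

1. We use the Mautner phenomenon only after smoothing along the unstable group. In this weak form it holds with a power saving (§4).
2. A correlation argument shows that the measure is almost $G$-invariant *on the thin part*, however small the mass of that part is (§§5–6).
3. We apply property (T) to the measure weighted by a small negative power of the norm of the shortest stabiliser element (§7). This replaces the repeated extraction of mass in [GMSY2].

The theorems of Nevo–Zimmer and Stuck–Zimmer are not used.

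## 2. Notation and the main technical theorem

We may assume $\Gamma\ne\{1\}$. Identify $G$ with $\operatorname{Ad}(G)\subset \mathrm{SL}(\mathfrak g)$ and write $gW$ for $\operatorname{Ad}(g)W$. Give $\mathfrak g$ the Cartan inner product associated with $K$, with norm $|\cdot|$. The operator norm satisfies $\|g^{-1}\|=\|g\|\ge1$ and $d(K,Kg)\asymp\log\|g\|$. Distances between matrices are measured in this norm.

Fix an Iwasawa decomposition $G=KAN$, with restricted root spaces $\mathfrak g_\beta$ and minimal parabolic subgroup $P=Z_G(A)N$. The roots in $\mathfrak n$ are the positive ones.

Let $Y=G/\Gamma$, with invariant measure $m$ normalised so that $m(Y)=\operatorname{vol}M$. Let $\Gamma_y$ be the stabiliser of $y\in Y$, and put
$$\lambda(y)=\min_{\gamma\in\Gamma_y\setminus\{1\}}\|\gamma\|,\qquad \rho(y)=\min\Big(1,\min_{\gamma\in\Gamma_y\setminus\{1\}}\|\gamma-1\|\Big).$$
Replacing $y$ by $gy$ changes each function by a factor of at most $\|g\|^2$. So both descend to $M$, and $\operatorname{inj}\asymp\log\lambda$.

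The norm of a signed measure is its total variation. For a measure $\sigma$ on $G$, we write $g\sigma$ and $\sigma g$ for its translates. For small $\varepsilon>0$, fix smooth probability densities $\kappa_\varepsilon$ on $G$, supported in $\{\|g-1\|\le\varepsilon\}$, with
$$\|\kappa_\varepsilon g-\kappa_\varepsilon\|\le C\|g-1\|/\varepsilon\qquad(g\in G).\tag{2.1}$$

We use three known facts.

**(SA)** A nondecreasing semialgebraic function $\phi:[2,\infty)\to[0,\infty)$ satisfies $\phi(Q)\le Q^k$ for some $k$. By the Tarski–Seidenberg theorem, a function defined by a first-order formula from semialgebraic data is semialgebraic [BCR, Ch. 2]. The operator norm, the group $G$, its parabolic subgroups, and their Levi factors and unipotent radicals are semialgebraic.

**(GLM)** There are $\delta,B_0>0$, depending only on $G$, such that
$$\int\rho(gy)^{-\delta}\,d\mu^{*n}(g)\le B_0\big(1+e^{-cn}\rho(y)^{-\delta}\big).\tag{2.2}$$
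This follows by iterating [GLM, Theorem 1.5], quoted as [FG, Theorem 2.1]; their discreteness radius is comparable to $\rho$. If $\Gamma$ is a lattice, then also $m\{\rho<\varepsilon\}\le C\varepsilon^\delta m(Y)$ [GLM, Theorem 1.2].

**(T)** There is $\varepsilon_T>0$ such that, in any unitary representation of $G$, a unit vector $\zeta$ with $\|g\zeta-\zeta\|\le\varepsilon_T$ for all $\|g\|\le\sqrt2$ is within $1/2$ of an invariant vector. This is property (T) [BHV].

Let $\nu$ be a probability measure on $Y$. We call $\nu$

* **tight** if $\int\rho^{-\delta}d\nu\le B:=2\cdot4^\delta B_0$;
* **$T$-invariant** if $\|p\nu-\nu\|\le1/T$ for all $p\in AN$ with $\|p\|\le T$.

A **test function** is a function $f:Y\to[-1,1]$ with $|f(gy)-f(y)|\le\|g-1\|$ for all $g\in G$ and $y\in Y$.

**Theorem 2.1.** *Let $Q\ge C$, and let $\nu$ be tight and $Q^C$-invariant. If $f$ is a test function vanishing outside $\{\lambda\le Q\}$ and $\|g\|\le2$, then*
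$$\Big|\int\big(f(gy)-f(y)\big)\,d\nu(y)\Big|\le C/Q .$$

Sections 3–6 prove this theorem.

## 3. Short stabiliser elements avoid standard parabolic subgroups

Let $G(Q)$ be the compact set of $\gamma\in G$ such that $\|\gamma\|\le Q$ and $\operatorname{dist}(\gamma,P')\ge1/Q$ for every maximal proper parabolic subgroup $P'\supset P$. The next lemma is a polynomial version of [FG, Lemmas 6.2–6.4].

**Lemma 3.1.** *If $Q\ge C$ and $\nu$ is tight and $Q^C$-invariant, then*
$$\nu\{y:\lambda(y)\le Q,\ \Gamma_y\cap G(Q^C)=\emptyset\}\le C/Q .$$

*Proof.* There are finitely many $P'$, so fix one. Write $P'=L'U'$ with $L'=Z_G(H')$, where one simple root takes the value $1$ on $H'\in\mathfrak a$ and the others vanish on it. Let $W_1,\dots,W_d$ be a basis of $\mathfrak u'$ consisting of root vectors. Then $[H',W_i]=k_iW_i$ with $k_i\ge1$.

An element of $G$ fixing $H'$ and all the $W_i$ also fixes the opposite nilradical pointwise, by duality under the Killing form. The two nilradicals generate a nonzero ideal of $\mathfrak g$, so this element is $1$.

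Put $r=Q^{-\lceil1/\delta\rceil}$, so that $\nu\{\rho<r\}\le B/Q$. By compactness and (SA), there is $\eta_1=Q^{-C}$ such that
$$\|\gamma\|\le Q^2,\ \ \|\gamma-1\|\ge r\quad\Longrightarrow\quad\max\Big(|\gamma H'-H'|,\ \max_i|\gamma W_i-W_i|\Big)>\eta_1 .$$
For $\eta\le\eta_1$, let $\mathcal E$ be the set of $y$ for which some $\gamma\in\Gamma_y\setminus\{1\}$ satisfies $\|\gamma\|\le Q^2$ and $|\gamma H'-H'|\le\eta$. Let $\mathcal E_i$ be the subset where $\gamma$ can be chosen to satisfy also $|\gamma W_i-W_i|>\eta_1$. Then $\mathcal E\subset\{\rho<r\}\cup\bigcup_i\mathcal E_i$.

Suppose $\rho(y)\ge r$ and $e^{\tau W_i}y\in\mathcal E_i$ with $\tau\in[0,1]$. Conjugating back gives $\gamma\in\Gamma_y$ with
$$\|\gamma\|\le CQ^2,\qquad|(\gamma-1)(H'+\tau k_iW_i)|\le C\eta,\qquad|(\gamma-1)W_i|\ge\eta_1/C .$$
For a given $\gamma$, this confines $\tau$ to an interval of length $C\eta/\eta_1$. The elements of $\Gamma_y$ of norm at most $CQ^2$ are $r/(CQ^2)$-separated, so there are at most $Q^C$ of them. Fubini's theorem and almost invariance give
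$$\nu(\mathcal E_i)\le C/Q+Q^C\eta/\eta_1 .$$
Fix $\eta$ to be a sufficiently large negative power of $Q$. Then $\nu(\mathcal E)\le C/Q$.

Put $b=\exp(-sH')$ with $e^{-s}=\eta/Q^2$, so $\|b\|\le Q^C$. Every $p\in P'$ is block triangular with respect to the eigenspaces of $\operatorname{ad}H'$. Its diagonal part $l\in L'$ satisfies $\|l\|\le\|p\|$ and $\|bpb^{-1}-l\|\le Ce^{-s}\|p\|$.

Suppose that $\gamma\in\Gamma_y\setminus\{1\}$ has $\|\gamma\|\le Q$ and $\|\gamma-p\|\le e^{-s}\|b\|^{-2}$ for some $p\in P'$. Then $\|b\gamma b^{-1}-l\|\le C\eta/Q$. Since $lH'=H'$, this gives $by\in\mathcal E$ for large $Q$. By almost invariance, such points $y$ have measure at most $C/Q$. ∎

## 4. A Mautner lemma with a power saving

In §§4–5 we fix a simple root $\alpha$. Let $H\in\mathfrak a$ satisfy $\alpha(H)=0$ and $\beta(H)=1$ for the other simple roots $\beta$. Put $a_s=\exp(sH)$ and $L=Z_G(H)$.

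Let $U$ and $U^-$ be the unipotent groups whose Lie algebras $\mathfrak u,\mathfrak u^-$ are the sums of the positive and the negative eigenspaces of $\operatorname{ad}H$. Let $V^\pm$ have Lie algebras $\mathfrak v^\pm=\mathfrak g_{\pm\alpha}\oplus\mathfrak g_{\pm2\alpha}$. Then $\mathfrak l=\mathfrak v^-\oplus\mathfrak g_0\oplus\mathfrak v^+$ and $P=(P\cap L)U$. For $s\ge0$, $u\in U$ and $w\in U^-$,
$$\|a_{-s}ua_s-1\|\le Ce^{-s}\|u\|,\qquad\|a_swa_{-s}-1\|\le Ce^{-s}\|w\|.\tag{4.1}$$

Each $g$ in the open set $\Omega=U^-LU$ factors uniquely and smoothly as $g=u^-(g)z(g)u^+(g)$. Let $\Omega(D)$ be the subset where all three factors have norm at most $D$.

Inner products and $\|\cdot\|_2$ in §§4–6 refer to $L^2(\nu)$. If $\nu$ is $T$-invariant and $T\ge\|a_1\|$, then $\|a_s\nu-\nu\|\le(1+|s|)/T$ for all $s$.

**Lemma 4.1.** *Let $t\ge D\ge\|a_1\|$, and let $\nu$ be $t$-invariant. Let $F:Y\to[-1,1]$ be Borel with $|F(a_sy)-F(y)|\le4|s|/t$ for all $s,y$. Let $\psi$ be a signed measure on $\{u\in U:\|u\|\le D\}$ with*
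$$\psi(U)=0,\qquad\|\psi\|\le2,\qquad\|\psi u-\psi\|\le D\|u-1\|\quad(u\in U).$$
*Then $\Psi(y)=\int F(uy)\,d\psi(u)$ satisfies $\|\Psi\|_2^2\le CD^2t^{-1/4}$.*

*Proof.* Put $\Theta(y)=\int\Psi(u^{-1}y)\,d\psi(u)$ and $\Theta_s(y)=\Theta(a_{-s}y)$. We have $|\Psi|\le2$ and $|\Theta|\le4$. For $u\in U$ we have $|\Psi(uy)-\Psi(y)|\le D\|u-1\|$, and therefore
$$|\Theta(uy)-\Theta(y)|\le2D^3\|u-1\|.$$
Almost invariance under $U$ gives, for every bounded Borel function $\phi$,
$$\langle\phi,\Theta\rangle=\int\Psi(y)\Big(\int\phi(uy)\,d\psi(u)\Big)d\nu(y)+O(\|\phi\|_\infty/t).\tag{4.2}$$

Take $\phi=\Theta_s$ with $s\ge0$. By (4.1) and $\psi(U)=0$, the inner integral is $O(D^4e^{-s})$. Using almost invariance under $a_s$, we get
$$|\langle\Theta_s,\Theta_{s'}\rangle|\le C\big(D^4e^{-|s-s'|}+t^{-1/2}\big)\qquad(0\le s,s'\le\sqrt t).$$
So the average $\bar\Theta$ of $\Theta_s$ over $s\in[0,\sqrt t]$ has $\|\bar\Theta\|_2\le CD^2t^{-1/4}$.

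Now take $\phi=F$ in (4.2). For $s\in[0,\sqrt t]$, the almost invariance of both $\nu$ and $F$ under $a_s$ gives
$$\|\Psi\|_2^2=\langle F,\Theta\rangle+O(1/t)=\langle F,\Theta_s\rangle+O(t^{-1/2}).$$
Average over $s$ and use $|\langle F,\bar\Theta\rangle|\le\|\bar\Theta\|_2$. ∎

Given a test function $f$ and large parameters $t$ and $D$, define
$$F(y)=\int_0^t\frac{2(t-s)}{t^2}\,f(a_sy)\,ds .$$
Since $L$ commutes with $a_s$, and by (4.1), we have for $l\in L$ and $w\in U^-$
$$|F(a_sy)-F(y)|\le\frac{4|s|}t,\quad|F(ly)-F(y)|\le\|l-1\|,\quad|F(wy)-F(y)|\le\frac{C\|w\|}t.\tag{4.3}$$
Let $\kappa=\kappa_{D^{-5}}$, let $\varphi$ be the image of $\kappa$ under $u^+$, and put
$$h(y)=\int F(g'y)\,d\kappa(g'),\qquad\Phi_y(l)=\int F(luy)\,d\varphi(u)\quad(l\in L).$$
Then $|\Phi_y|\le1$, and (4.3) gives a Lipschitz bound that does not depend on $D$ or $t$:
$$|\Phi_y(l')-\Phi_y(l)|\le\|l\|\,\|l'-l\|.\tag{4.4}$$

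The next lemma says that, for most $y$, the function $g\mapsto h(gy)$ essentially depends only on $z(g)$.

**Lemma 4.2.** *Let $D\ge C$ and $t\ge D^C$, and let $\nu$ be $t$-invariant. There is a Borel set $Y_0$ with $\nu(Y_0)\ge1-1/D$ such that*
$$|h(gy)-\Phi_y(z(g))|\le1/D\qquad\text{for all }y\in Y_0,\ g\in\Omega(D).$$

*Proof.* Let $g=wzu\in\Omega(D)$ and $g'\in\operatorname{supp}\kappa$. Then $w^{-1}g'w=w_1z_1u_1\in U^-LU$, with all three factors within $CD^{-3}$ of $1$. Hence
$$g'g=(ww_1)(z_1z)(z^{-1}u_1z\,u).$$
Let $\varphi_g$ be the law of $u^+(g'g)$ when $g'$ has law $\kappa$; thus $\varphi_1=\varphi$. The measure $\varphi_g$ is supported on elements of norm at most $2D$. By (4.3),
$$h(gy)-\Phi_y(z)=\Psi_g(y)+O(D^{-3}),\qquad\Psi_g(y):=\int F(zu'y)\,d(\varphi_g-\varphi)(u').$$
For $u'\in U$ we have $u^+(g'g)u'=u^+\big(g'(gu'g^{-1})g\big)$. Since $\|g\|\le D^3$, (2.1) gives
$$\|\varphi_gu'-\varphi_g\|\le CD^{11}\|u'-1\|.$$
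Apply Lemma 4.1 to $y\mapsto F(zy)$, with $CD^{11}$ in place of $D$. It gives $\|\Psi_g\|_2^2\le CD^{22}t^{-1/4}$.

By (2.1) and (4.4), the function $(w,z,u)\mapsto h(wzuy)-\Phi_y(z)$ is $D^C$-Lipschitz on $\Omega(D)$, uniformly in $y$. So there is a net of at most $D^C$ points of $\Omega(D)$, independent of $y$, such that every value of this function is within $1/(3D)$ of its value at a point of the net.

Let $Y_0$ be the set where $|\Psi_g|\le1/(3D)$ for every $g$ in the net. By Chebyshev's inequality, its complement has measure at most $D^Ct^{-1/4}$. This is at most $1/D$ once $t$ exceeds a sufficiently large power of $D$. ∎

We record two consequences. Let $y\in Y_0$, and let $l\in L$ with $\|l\|\le D^{1/3}$.

If $\gamma\in\Gamma_y$, $u\in U$, $\|u\|\le D^{1/3}$ and $u\gamma\in\Omega(D^{1/3})$, then
$$|\Phi_y(l\,z(u\gamma))-\Phi_y(l)|\le2/D.\tag{4.5}$$
Indeed, $lu\gamma$ and $lu$ lie in $\Omega(D)$, have $L$-components $l\,z(u\gamma)$ and $l$, and send $y$ to the same point.

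If $v\in L$, $\|v\|\le D^{1/3}$ and $vy\in Y_0$, then
$$|\Phi_{vy}(l)-\Phi_y(lv)|\le2/D,\tag{4.6}$$
because both terms are within $1/D$ of $h(lvy)$.

## 5. From one stabiliser element to invariance under $V^-$

We first show that the elements $z(u\gamma)$ in (4.5) move in all the directions of $\mathfrak v^-$ as $u$ varies. Let $\pi:\mathfrak g\to\mathfrak v^-$ be the projection with kernel $\mathfrak u^-\oplus\mathfrak p$, where $\mathfrak p=\operatorname{Lie}(P)$.

**Lemma 5.1.** *Let $Q\ge2$ and $\gamma\in G(Q)$. After possibly replacing $\gamma$ by $\gamma^{-1}$, there is $u\in U$ with $\|u\|\le Q^C$ and $u\gamma\in\Omega(Q^C)$ such that $w=u^-(u\gamma)$ has the following property. Every $E\in\mathfrak v^-$ equals $\pi(w^{-1}W)$ for some $W\in\mathfrak u$ with $|W|\le Q^C|E|$.*

*Proof.* Put
$$\mathcal O=\{g\in\Omega:\ u^-(g)^{-1}\mathfrak u+\mathfrak u^-+\mathfrak p=\mathfrak g\}.$$
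This set is open and right $P$-invariant. It is also left $(P\cap L)$-invariant, because $P\cap L$ preserves $\mathfrak u$ and $\mathfrak u^-+\mathfrak p$.

Consider a reduced word $r_{\beta_1}\cdots r_{\beta_k}$ in the simple reflections that represents the Bruhat cell $P\gamma P$. Every simple root occurs in it, since $\gamma$ lies in no proper standard parabolic subgroup. As $G$ is simple of rank at least two, there is a simple root $\beta$ with $\langle\alpha,\beta\rangle<0$. Replacing $\gamma$ by $\gamma^{-1}$ reverses the word. So we may assume that an occurrence of $\alpha$ precedes an occurrence of $\beta$.

We have $P\gamma P=(Pr_{\beta_1}P)\cdots(Pr_{\beta_k}P)$. The closure of $Pr_{\beta_i}P$ is the group $P\cup Pr_{\beta_i}P$, which contains $1$ and $\exp\mathfrak g_{-\beta_i}$. Let $\dot r\in L$ represent $r_\alpha$. It follows that the closure of $P\gamma P$ contains $\dot r\exp\mathfrak g_{-\beta}$. In particular it contains an element
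$$g_0=\exp(E')\,\dot r,\qquad 0\ne E'\in\mathfrak g_{-\beta'},\quad\beta'=r_\alpha\beta .$$

We claim that $g_0\in\mathcal O$. Since $\beta'(H)=1$, we have $u^-(g_0)=\exp E'$. For $j\in\{1,2\}$ and $W\in\mathfrak g_{\beta'-j\alpha}\subset\mathfrak u$,
$$\pi(\exp(-E')W)=-[E',W].$$
Now $E'$ is the lowering element of an $\mathfrak{sl}_2$-triple for the root $\beta'$. This triple acts on $\bigoplus_i\mathfrak g_{-j\alpha+i\beta'}$, and the summands are its weight spaces. The space $\mathfrak g_{-j\alpha}$ has negative weight, because $\langle\alpha,\beta'\rangle>0$. In a finite-dimensional $\mathfrak{sl}_2$-module, every vector of negative weight is in the image of the lowering operator. Hence $[E',\mathfrak g_{\beta'-j\alpha}]=\mathfrak g_{-j\alpha}$, which proves the claim.

Thus $\mathcal O$ meets $P\gamma P$. By the invariance properties of $\mathcal O$, there is $u\in U$ with $u\gamma\in\mathcal O$. This gives the lemma with some finite bound in place of $Q^C$.

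The same $u$ and the same choice of $\gamma^{\pm1}$ work, with a uniform bound, in a neighbourhood of $\gamma$. So some finite bound works on all of the compact set $G(Q)$. The infimum of such bounds is a nondecreasing semialgebraic function of $Q$, and (SA) finishes the proof. ∎

**Proposition 5.2.** *There is $C_0=C_0(G)$ with the following property. Let*
$$Q\ge C_0,\qquad J\ge Q^{C_0},\qquad D\ge J^{C_0},\qquad t\ge D^{C_0},$$
*with $J$ an integer. Let $\nu$ be $t$-invariant and let $f$ be a test function. For all $y$ outside a set of measure at most $C_0/J$, if $\Gamma_y\cap G(Q)\ne\emptyset$, then*
$$|\Phi_y(v^-)-\Phi_y(1)|\le Q^{C_0}/J\qquad\text{for all }v^-\in V^-\text{ with }\|v^-\|\le2 .$$

*Proof.* The constants $C$ below do not depend on $C_0$, which is chosen large in terms of them.

Fix a basis of $\mathfrak v^+$ consisting of root vectors. For each basis vector $X$, fix an $\mathfrak{sl}_2$-triple $(X,H_X,E_X)$ with $H_X\in\mathfrak a$ and $E_X$ in the opposite root space. Let $Y_0$ be given by Lemma 4.2, and put
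$$Y_1=\{y\in Y_0:\Gamma_y\cap G(Q)\ne\emptyset\}.$$

**Step 1: one-parameter subgroups.** *For $y\in Y_1$ and $E=E_X$, there is $Z\in\mathfrak g_0\oplus\mathfrak v^+$ with $|Z|\le Q^C$ such that*
$$|\Phi_y(le^{\tau(E+Z)})-\Phi_y(l)|\le D^{-1/4}\qquad\Big(\|l\|\le D^{1/10},\ |\tau|\le\frac1{1+|E+Z|}\Big).\tag{5.1}$$

Take $\gamma\in\Gamma_y$ and $u,w,W$ from Lemma 5.1. Define $Z$ by requiring that $E+Z$ be the $\mathfrak l$-component of $w^{-1}W$. For $|\tau|\le D^{-1/2}$, put $z_\tau=z(\exp(\tau w^{-1}W))$. Taylor's formula gives
$$z_\tau=e^{\tau(E+Z)}+O(Q^C/D).$$
The element
$$e^{\tau W}u\gamma=w\exp(\tau w^{-1}W)\,z(u\gamma)\,u^+(u\gamma)$$
lies in $\Omega(Q^C)$ and has $L$-component $z_\tau z(u\gamma)$.

Let $\|l\|\le CD^{1/10}$. Apply (4.5) once with $e^{\tau W}u$ and once with $u$. This shows that $\Phi_y(l)$ and $\Phi_y(lz_\tau)$ are both within $2/D$ of $\Phi_y(lz_\tau z(u\gamma))$. By (4.4),
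$$|\Phi_y(le^{\tau(E+Z)})-\Phi_y(l)|\le Q^CD^{-4/5}.$$
For $\tau$ in the range of (5.1), iterate this at most $\lceil D^{1/2}\rceil$ times. All intermediate elements have norm at most $CD^{1/10}$. The total error is at most $Q^CD^{-3/10}\le D^{-1/4}$.

**Step 2: invariance under $V^+$.** For each basis vector $X$, let $\mathcal B_X$ be the set of $y\in Y_1$ such that $e^{kJX}y\notin Y_1$ for all $k=1,\dots,J$. The translates $e^{kJX}\mathcal B_X$, $0\le k\le J$, are pairwise disjoint, and $\|e^{kJX}\|\le J^C\le t$. Hence $\nu(\mathcal B_X)\le2/J$.

The exceptional set in the proposition is $(Y\setminus Y_0)\cup\bigcup_X\mathcal B_X$. From now on, fix $y\in Y_1\setminus\bigcup_X\mathcal B_X$. *We claim that*
$$|\Phi_y(lv)-\Phi_y(l)|\le(Q\|l\|\|v\|)^C/J\qquad(l\in L,\ v\in V^+).\tag{5.2}$$

For a basis vector $X$, choose $j\in[J,J^2]$ such that $v_0=e^{jX}$ satisfies $v_0y\in Y_1$. Apply Step 1 at $v_0y$ with $E=E_X$, and transfer the result to $y$ by (4.6). This gives
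$$|\Phi_y(l\,v_0^{-1}e^{\tau(E+Z)}v_0)-\Phi_y(l)|\le D^{-1/4}+4/D\le1/J\qquad(\|l\|\le J,\ |\tau|\le j^{-2}).\tag{5.3}$$
Since $k\alpha$ is not a root for $k\ge3$, we have $(\operatorname{ad}X)^3Z=0$. Therefore
$$v_0^{-1}(E+Z)=E-jH_X-j^2X+Z-j[X,Z]+\tfrac{j^2}2[X,[X,Z]].$$
It follows that
$$-j^{-2}v_0^{-1}(E+Z)=\tilde X+O(Q^C/J),\qquad\tilde X:=X-\tfrac12[X,[X,Z]].$$
Here $|\tilde X|\le Q^C$ and $\tilde X-X\in\mathfrak g_{2\alpha}$. If $X\in\mathfrak g_{2\alpha}$, then $\tilde X=X$.

Take $\tau=-\sigma/j^2$ in (5.3) and use (4.4). We obtain
$$|\Phi_y(le^{\sigma\tilde X})-\Phi_y(l)|\le Q^C\|l\|^2/J\qquad\Big(|\sigma|\le\frac1{1+|\tilde X|}\Big).\tag{5.4}$$
This holds for all $l\in L$, since it is trivial when $\|l\|>J$.

Every $v\in V^+$ can be written as $\prod_Xe^{\sigma_X\tilde X}$ with $|\sigma_X|\le(Q\|v\|)^C$. To see this, first choose the coefficients for $X\in\mathfrak g_\alpha$ to match $v$ modulo the central subgroup $\exp\mathfrak g_{2\alpha}$, and then choose the others. Cut each factor into pieces to which (5.4) applies. Since $V^+$ is unipotent, the number of pieces and the norms of all partial products are at most $(Q\|v\|)^C$. Summing the errors proves (5.2).

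**Step 3: invariance under $V^-$.** Choose a basis vector $X\in\mathfrak g_\alpha$, and apply Step 1 at $y$ with $E=E_X$. Put $g=e^{\tau(E+Z)}$, and fix $H_0\in\mathfrak a$ with $\alpha(H_0)=1$. Then $\pi(pH_0)=0$ for every $p\in P$, whereas for $\tau$ in the range of (5.1),
$$\pi(gH_0)=\tau E+O(Q^C\tau^2).$$
Take $\tau$ to be a sufficiently large negative power of $Q$. Then $\|g\|\le2$ and $\operatorname{dist}(g,P)\ge Q^{-C}$, and (5.1) applies to both $g$ and $g^{-1}$.

By the Bruhat decomposition $L\setminus P=V^+\dot r(P\cap L)$, there is a unique $v_1\in V^+$ with $g\in v_1\dot r(P\cap L)$. It depends continuously and semialgebraically on $g\in L\setminus P$, so $\|v_1\|\le Q^C$ by (SA). Moreover, $gV^+g^{-1}=v_1V^-v_1^{-1}$. Hence every $v^-\in V^-$ with $\|v^-\|\le2$ can be written as
$$v^-=v_1^{-1}\,g\,v_2\,g^{-1}\,v_1,\qquad v_2\in V^+,\quad\|v_2\|\le Q^C.$$
Apply (5.2) three times and (5.1) twice. This gives $|\Phi_y(v^-)-\Phi_y(1)|\le Q^C/J$. ∎

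## 6. Proof of Theorem 2.1

First suppose that $g=v\in V^-$ for some simple root $\alpha$. Put $\xi(y)=f(vy)-f(y)$. Then $\xi/5$ is a test function, and $\xi$ vanishes outside $\{\lambda\le4Q\}$.

Apply Lemma 3.1 with $Q^2$ in place of $Q$. It gives $Q_1=Q^C$ such that, outside a set of measure $C/Q^2$, every $y$ with $\xi(y)\ne0$ has $\Gamma_y\cap G(Q_1)\ne\emptyset$. Now apply Proposition 5.2 with the parameters
$$Q_1,\qquad J=\lceil Q_1^{C_0}Q^2\rceil,\qquad D=J^{C_0},\qquad t=D^{C_0}.$$
These are bounded by a fixed power of $Q$, so we may assume that $\nu$ is $t^2$-invariant. We obtain
$$\Big|\int\xi(y)\big(\Phi_y(v)-\Phi_y(1)\big)\,d\nu(y)\Big|\le C/Q^2.\tag{6.1}$$

Put $\bar\xi(y)=t^{-1}\int_0^t\xi(a_sy)\,ds$. Almost invariance under $a_s$ gives $\int\bar\xi\,d\nu=\int\xi\,d\nu+O(1/t)$. Since $v$ commutes with $a_s$, it also gives
$$\|\bar\xi\|_2^2=\int_0^t\frac{2(t-s)}{t^2}\langle\xi,\xi\circ a_s\rangle\,ds+O(1/t)=\int\xi(y)\big(F(vy)-F(y)\big)\,d\nu(y)+O(1/t).$$
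In the last integral, replace $y$ by $uy$ and average over $u$ with respect to $\varphi$. This costs $O(1/t^2)$. On the support of $\varphi$ we have $\xi(uy)=\xi(y)+O(D^{-5})$. So that integral differs from the one in (6.1) by $O(1/D)$. Therefore $\|\bar\xi\|_2\le C/Q$, and hence $|\int\xi\,d\nu|\le C/Q$.

For $g\in N$, the conclusion follows directly from almost invariance.

The group $N$ and the groups $V^-$, for all simple roots $\alpha$, generate $G$. By Baire's theorem and compactness, every $g$ with $\|g\|\le2$ is a product $g_1\cdots g_k$ of $k\le C$ elements of these groups, each of norm at most $2$. Put $f_i(y)=f(g_1\cdots g_{i-1}y)$. Then
$$f(gy)-f(y)=\sum_i\big(f_i(g_iy)-f_i(y)\big),$$
and each $f_i/C$ is a test function vanishing outside $\{\lambda\le CQ\}$. The cases already treated, with $CQ$ in place of $Q$, finish the proof. ∎

## 7. The mass of the thin part

For a measure $\omega$ on $Y$, put $S(\omega)=\{gy:\|g\|\le2,\ y\in\operatorname{supp}\omega\}$. The next lemma is a form of the lattice criterion in [GMSY2, §1.3]. We include a proof.

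**Lemma 7.1.** *There is $\eta_0=\eta_0(G)>0$ with the following property. Let $\omega$ be a probability measure on $Y$ such that*
$$\Big|\int(f(gy)-f(y))\,d\omega(y)\Big|\le\eta_0$$
*for all test functions $f$ and all $\|g\|\le2$. Then $m(Y)<\infty$ and $m(S(\omega))\ge\frac34m(Y)$.*

*Proof.* Let $\phi:Y\to[-1,1]$ be Borel. By (2.1), the function $y\mapsto\int\phi(g'y)\,d\kappa_\varepsilon(g')$ is $C/\varepsilon$ times a test function. Hence
$$\|\kappa_\varepsilon*\sigma*\omega-\kappa_\varepsilon*\omega\|\le C\eta_0/\varepsilon$$
for every probability measure $\sigma$ on $\{\|g\|\le2\}$.

Fix a smooth probability density $\sigma_0$ supported in $\{\|g\|\le\sqrt2\}$. For $\sigma=g\sigma_0$ with $\|g\|\le\sqrt2$, we have $\|\kappa_\varepsilon*\sigma-\sigma\|\le C\varepsilon$. Write $\sigma_0*\omega=\zeta^2m$ with $\zeta\ge0$. Then, for $\|g\|\le\sqrt2$,
$$\|g\zeta-\zeta\|_{L^2(m)}^2\le\|g\sigma_0*\omega-\sigma_0*\omega\|\le C\varepsilon+C\eta_0/\varepsilon .$$
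Choose $\varepsilon$, and then $\eta_0$, so that the right side is at most $\varepsilon_T^2$. By (T), the projection of $\zeta$ to the invariant vectors has squared norm at least $3/4$. Invariant vectors are constant, so $m(Y)<\infty$. By the Cauchy–Schwarz inequality,
$$\frac34\le\frac{(\int\zeta\,dm)^2}{m(Y)}\le\frac{m(S(\omega))}{m(Y)}.\qquad∎$$

Fix $\theta=\theta(G)\in(0,1/4]$ so small that $\theta\le\eta_0/8$ and $e^{-\operatorname{inj}}\le\lambda^{-\theta}$.

**Theorem 7.2.** *Let $Q\ge C$, and let $\nu$ be tight and $Q^C$-invariant. Suppose that $m(Y)=\infty$ or that $m(S(\nu))\le\frac12m(Y)$. Then*
$$\int\lambda^{-\theta}\,d\nu\le2Q^{-\theta}.$$

*Proof.* Put $\chi=\max(\lambda^{-\theta}-Q^{-\theta},0)$. Since $|\log\lambda(gy)-\log\lambda(y)|\le2\log\|g\|$, the function $\chi$ is a test function. For $\|g\|\le2$ it satisfies
$$|\chi(gy)-\chi(y)|\le(4^\theta-1)\lambda(y)^{-\theta}\le2\theta\big(\chi(y)+Q^{-\theta}\big).$$
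It suffices to show that $I:=\int\chi\,d\nu\le Q^{-\theta}$. Suppose not, and put $\omega=\chi\nu/I$.

If $f$ is a test function, then $f\chi/2$ is a test function vanishing outside $\{\lambda\le Q\}$. By Theorem 2.1, for $\|g\|\le2$,
$$I\,\Big|\int(f(gy)-f(y))\,d\omega\Big|\le\Big|\int\big((f\chi)(gy)-(f\chi)(y)\big)d\nu\Big|+\int|\chi(gy)-\chi(y)|\,d\nu\le\frac CQ+4\theta I .$$
After division by $I$, the right side is at most $CQ^{\theta-1}+4\theta$. This is at most $\eta_0$ for large $Q$. Since $S(\omega)\subset S(\nu)$, Lemma 7.1 contradicts the hypothesis. ∎

## 8. The random walk

Let $m_K$ be the Haar probability measure on $K$. Let $\tilde\mu$ be the image of $\mu$ under the projection $G=K\cdot AN\to AN$. Bi-$K$-invariance gives $\mu=m_K*\tilde\mu$ and $\mu*m_K=\mu$, and hence
$$\mu^{*n}=m_K*\tilde\mu^{*n}.\tag{8.1}$$
Fix a smooth bi-$K$-invariant probability density $\sigma_1$ supported in $\{\|g\|\le2\}$. The next lemma is an analogue, for $\mu$, of the quantitative Furstenberg decomposition of the heat kernel in [GMSY1].

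**Lemma 8.1.** *For $n\ge C$ and $p\in AN$ with $\|p\|\le n$,*
$$\|p\,\tilde\mu^{*n}*\sigma_1-\tilde\mu^{*n}*\sigma_1\|\le n^{-1/3}.$$

*Proof.* Let $p_i=\exp(H_i)q_i$ be independent with law $\tilde\mu$, where $H_i\in\mathfrak a$ and $q_i\in N$. These variables are bounded. By the Cartan decomposition, we may assume that $s_0\in A\setminus\{1\}$. We need two facts about $H_1$.

First, $\mathbb EH_1$ is the Lyapunov vector of $\mu$, that is, the average of the Iwasawa cocycle. The support $Ks_0K$ generates a Zariski dense semigroup, because $\mathfrak k$ is a maximal subalgebra of $\mathfrak g$ and is not normalised by $s_0$. For a compactly supported Zariski dense measure, the Lyapunov vector lies in the open positive Weyl chamber [BQ, Theorem 10.9].

Second, $H_1$ is the image of a Haar-random $k\in K$ under the analytic map sending $k$ to the logarithm of the $A$-part of $s_0k$. By Kostant's convexity theorem [Ko], the image of this map is the convex hull of the Weyl orbit of $\log s_0$, which has nonempty interior. By Sard's theorem and analyticity, the map is a submersion almost everywhere. So the law of $H_1$ is absolutely continuous, and the law of $H_1+H_2$ dominates a positive multiple of the uniform measure on a cube. It follows that, for $W\in\mathfrak a$,
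$$\|\operatorname{law}(W+H_1+\dots+H_k)-\operatorname{law}(H_1+\dots+H_k)\|\le C(1+|W|)/\sqrt k.\tag{8.2}$$
Indeed, outside an event of exponentially small probability, at least $ck$ of the pairs $H_{2i-1}+H_{2i}$ are drawn from the uniform component. Their sum has a product density whose factors are unimodal and of height $O(k^{-1/2})$.

Put $k=\lfloor n/2\rfloor$, and write
$$p_k\cdots p_1=a'q',\qquad p_n\cdots p_{k+1}=a''q'',$$
with $a',a''\in A$ and $q',q''\in N$. By the first fact and Hoeffding's inequality, the following holds with probability $1-O(1/n)$: for every positive root $\beta$ and all relevant $i$,
$$\beta(H_1+\dots+H_i)\ge ci-\sqrt n,\qquad\beta(H_{k+1}+\dots+H_{k+i})\ge ci-\sqrt n .$$
Work on this event. The element $q'$ is the product of the conjugates $b_i^{-1}q_ib_i$, where $b_i=\exp(H_1+\dots+H_{i-1})$. Each conjugate has logarithm of norm at most $Ce^{\sqrt n}$. Since $N$ is nilpotent, $\|q'\|\le e^{C\sqrt n}$. The same bound holds for $q''$.

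Write $p=aq$ with $a\in A$ and $q\in N$. Then $\|a\|\le n$ and $\|q\|\le n^2$, and
$$p\,p_n\cdots p_1=a\,a''a'q'\cdot q^*,\qquad q^*=(a'q')^{-1}\big(a''^{-1}qa''\,q''\big)(a'q').$$
The middle factor of $q^*$ lies in $N$ and has norm at most $e^{C\sqrt n}$. Conjugation by $a'^{-1}$ contracts $\mathfrak n$ by a factor $e^{-cn}$. Hence $\|q^*-1\|\le e^{-cn+C\sqrt n}$, and so $\|q^*\sigma_1-\sigma_1\|=O(1/n)$.

Therefore $p\,\tilde\mu^{*n}*\sigma_1$ is within $O(1/n)$ of the unconditioned law of $a\,a''a'q'g_0$, where $g_0$ is an independent element of law $\sigma_1$. The same holds for $p=1$, with $a=1$. Since $a''$ is independent of $a'q'g_0$, (8.2) bounds the distance between these two laws by $C(\log n)/\sqrt n$. ∎

**Proof of Theorem 1.1.** Lift $x$ to $y\in Y$. Let $\nu$ be the image of $\tilde\mu^{*n}*\sigma_1$ under $g\mapsto gy$. By Lemma 8.1, $\nu$ is $n^{1/3}$-invariant.

Bi-$K$-invariant measures commute under convolution, so (8.1) gives $m_K*\tilde\mu^{*n}*\sigma_1=\sigma_1*\mu^{*n}$. Consequently
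$$\int\rho^{-\delta}d\nu\le4^\delta\,\mathbb E\rho(x_n)^{-\delta},\qquad\mathbb E\lambda(x_n)^{-\theta}\le4^\theta\int\lambda^{-\theta}d\nu .$$
By (2.2), $\nu$ is tight when $n\ge C\log(2/\rho(x))$.

The set $S(\nu)$ is contained in $\{gy:\|g\|\le e^{Cn}\}$, so $m(S(\nu))\le e^{Cn}$. This is at most $m(Y)/2$ when $n\le c\log\operatorname{vol}M$. Theorem 7.2, with $Q$ a small fixed power of $n$, now gives
$$\mathbb Ee^{-\operatorname{inj}(x_n)}\le\mathbb E\lambda(x_n)^{-\theta}\le Cn^{-c}.$$
The probability bound follows from Markov's inequality. ∎

**Proof of Corollary 1.2.** Each step of the walk has length at most $\ell=d(K,Ks_0)$. So $x_n\in B(x,R)$ for $n=\lfloor R/(2\ell)\rfloor$. By Theorem 1.1, some value of $x_n$ satisfies $\operatorname{inj}(x_n)\ge c\log n-\log C$. This gives the claim after adjusting the constants. ∎

**Proof of Corollary 1.3.** We may assume that $V$ is large. Put $n=\lfloor c\log V\rfloor$, and choose $x$ according to normalised volume. Then $x_n$ has the same law as $x$. By (GLM), the condition $C\log(2/\rho(x))\le n$ fails with probability at most $Ce^{-cn}$. Theorem 1.1 therefore gives
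$$\frac1V\int_Me^{-\operatorname{inj}}\le C(\log V)^{-c}.$$
Apply Markov's inequality. ∎

**Proof of Corollary 1.4.** The normal closure $\Lambda$ of $\gamma$ has finite index, by Margulis' normal subgroup theorem [Ma]. Fix a compact set $\mathcal C\subset G$ whose image has at least half the measure of $G/\Gamma$. Every point of $G/\Lambda$ above $g\Gamma$, with $g\in\mathcal C$, has stabiliser $g\Lambda g^{-1}$, which contains $g\gamma g^{-1}$. Hence $\operatorname{inj}\le C\log(C_\Gamma\|\gamma\|)$ on at least half of $K\backslash G/\Lambda$. Corollary 1.3 then gives $\log\operatorname{vol}(K\backslash G/\Lambda)\le C_\Gamma\|\gamma\|^C$, after enlarging the constants. Since this volume equals $[\Gamma:\Lambda]\operatorname{vol}M$, the bound on the index follows. ∎
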